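\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[left=3.2cm,right=3.2cm,top=2.4cm,bottom=2.4cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hd}{\mathcal{H}^{d-1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\mathrm{dist}}
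\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ed}{{\bf e}_d}
\newcommand{\msym}{\mathbb{M}^{d\times d}_{\rm sym}}

\title[Crack growth without interpenetration]{Quasistatic crack growth without interpenetration in linearized elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Francfort--Marigo model of brittle fracture is considered in linearized elasticity, under the condition that the lips of a crack may open or slide, but not overlap. Existence of a globally stable quasistatic evolution is established in every dimension, for displacements confined to a bounded set and with no assumption on the path or on the topology of the cracks. It is also shown that without the confinement the time-incremental problems may have no solution.

The constraint is not compatible with the usual transfer of jump sets, since finely corrugated cracks interlock. It is proved that the cracks of the time-discrete scheme contain an almost flat sheet near almost every point of the limit crack. The jump of a competitor is then moved onto this sheet by means of cuts of small area, whose fragments are displaced rigidly so as to carry the overlapping volume into the opening of the crack.
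\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A brittle body relieves stress by cracking. In the variational model of Francfort and Marigo \cite{FM:1998,BFM:2008} the crack is an unknown of the problem, and its growth is governed by irreversibility, by the minimality at each time of the sum of the \emph{elastic energy} and the \emph{surface energy}, and by the balance of energy. In linearized elasticity this sum does not change when the displacement $u$ is replaced by $-u$. Tension and compression are therefore not distinguished, and a compressed bar can lower its energy by breaking into two halves which pass through each other. This is excluded by the \emph{non-interpenetration condition}
\begin{equation}\label{noninter}
[u]\cdot\nu_u\ge0\qquad\text{on }J_u,
\end{equation}
where $J_u$ is the jump set of $u$, $\nu_u$ is its normal, and $[u]$ is the jump.

In this paper we prove that quasistatic evolutions satisfying \eqref{noninter} exist. In the absence of the constraint, existence was obtained in \cite{DT:2002,Ch:2003} for planar cracks with a bounded number of connected components. For arbitrary cracks it was obtained in \cite{FL:2003} for antiplane shear, in \cite{DFT:2005} for nonlinear elasticity, and in \cite{FS:2018} for planar linearized elasticity. In finite elasticity, where non-interpenetration means injectivity \cite{GP:2008}, the problem was solved by Dal Maso and Lazzaroni \cite{DL:2010} for bodies confined to a compact container. Condition \eqref{noninter} has been studied for prescribed crack paths \cite{KK:2000,KS:2013} and, for free cracks, in static problems \cite{CCF:2018,ADF:2023}. We are not aware of an existence result for the evolution of a free crack under \eqref{noninter}, even in the plane.

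Let $\Omega\subset\R^d$, $d\ge2$, be the reference configuration. The displacement is prescribed to be $g(t)$ on $\Omega'\setminus\Omega$, where $\Omega'\supset\Omega$ is open, so that cracks may run along the \emph{Dirichlet boundary} $\Omega'\cap\p\Omega$. We fix $M>0$, and we call $u\in SBD^2(\Omega')$ admissible at time $t$ if it attains the datum, satisfies \eqref{noninter}, and $|u-g(t)|\le M$. The energy of such a displacement and of a rectifiable crack $\Gamma\supset J_u$ is
$$
\mathcal E(\Gamma,u):=\int_\Omega\CC e(u):e(u)\,dx+\hd(\Gamma),
$$
where $e(u)$ is the linear strain and $\CC$ is a bounded, measurable and uniformly positive-definite elasticity tensor. The precise assumptions, which allow for piecewise $C^1$ Dirichlet boundaries, are listed in Subsection \ref{subsec:results}. In terms of $u$ our result reads as follows.

\medskip
\noindent\textbf{Main Theorem.}
{\it Let $g\in W^{1,1}(0,T;H^1(\Omega';\R^d))$. From every stable initial configuration there starts an evolution $t\mapsto(\Gamma(t),u(t))$, with $u(t)$ admissible, $J_{u(t)}\subset\Gamma(t)$, and $\Gamma(t)$ increasing, such that for every $t\in[0,T]$
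$$
\mathcal E(\Gamma(t),u(t))\le\mathcal E(\Gamma(t)\cup J_w,w)\qquad\text{for all $w$ admissible at time $t$,}
$$
and
$$
\mathcal E(\Gamma(t),u(t))=\mathcal E(\Gamma(0),u(0))+2\int_0^t\!\!\int_\Omega\CC e(u):e(\dot g)\,dx\,d\tau .
$$}

The constant $M$ is arbitrary. It plays the role of the container of \cite{DL:2010} and of the $L^\infty$-bound of \cite{CCF:2018}. In contrast with the unconstrained problem of \cite{FS:2018}, some confinement is needed already for a single time step: Proposition \ref{prop:wedge} shows that without it the minimum may not be attained. As in \cite{FL:2003,DL:2010}, our cracks are rectifiable sets, and we make no claim on their regularity.

The evolution is obtained by time discretization, and the difficulty is to show that minimality survives in the limit. This is usually done with the \emph{jump transfer} of \cite{FL:2003}, which moves the jump of a competitor from the limit crack $\Gamma$ to the approximating cracks $\Gamma_n$. Under \eqref{noninter} such a transfer is in general impossible. A fine sawtooth converges to a segment, along which the body slides freely, whereas the teeth interlock (Remark \ref{rem:sawtooth}). Moreover, even if $\Gamma_n$ is flat, the competitor may have microcracks accumulating everywhere on $\Gamma$, and reflecting it, composing it with a change of variables, or cutting it destroys \eqref{noninter}.

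Our proof shares an idea with the compactness argument of Kholmatov and Piovano \cite[Section 3]{KP:2020} for stress-driven rearrangement instabilities. There the necks of a planar set are cut by extra boundary of vanishing length, the resulting pieces receive independent rigid displacements, and a volume constraint is restored by a small piece that stores no elastic energy. We use the cutting of necks in Lemma \ref{lem:separation}, in any dimension and with no bound on the number of components. The proof has three parts.

First, we show that almost every point of $\Gamma$ is \emph{created} with multiplicity one: at some earlier time the limit displacement jumps there, while the area of the discrete cracks around the point exceeds that of a hyperplane by an arbitrarily small factor. The idea of ruling out oscillations at the time when a crack first appears, before stability is known, is due to Crismale and Friedrich \cite{CF:2026}, who introduced it for scalar cohesive fracture. Here it reduces to testing the discrete problem with convex combinations, which preserve \eqref{noninter}.

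Second, we prove that at such points $\Gamma_n$ contains most of a Lipschitz graph of small slope (Proposition \ref{prop:sheet}). For this we need to know that $\Gamma_n$ separates the two sides after cuts of small area are added. In the plane results of this type were obtained in \cite{FS:2018}. In Lemma \ref{lem:separation} we cut the necks at all scales, together with the \emph{hinges} around which neighboring pieces can rotate.

Third, we move the jump of the competitor onto the graph (Proposition \ref{prop:local}). We open the crack slightly, and near it we replace the competitor by two rigid displacements, using the Korn inequality of \cite{CCS:2022}. This produces an overlap on a small set, which is too expensive to remove elastically. We drain the overlapping volume into the opening through thin channels made of rigid fragments (Lemma \ref{lem:drain}). The channels form a dyadic tree, as in branched transport \cite{Xia:2003}. The fragments move too much to respect the confinement, but De Giorgi's device of averaging over many disjoint layers reduces their displacement as much as needed.

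Section \ref{sec:setting} contains the model and the statements. The flat sheets are found in Section \ref{sec:sheets}, the jump transfer is carried out in Section \ref{sec:transfer}, and the evolution is constructed in Section \ref{sec:existence}. In the Appendix we state the two results on $SBD$ functions on which we rely, and we discuss the confinement.

\section{Mathematical setting}\label{sec:setting}

Points of $\R^d$ are written as $x=(x',x_d)$, and $\ed$ is the last vector of the standard basis. We set $U_r:=(-r,r)^d$ and $U'_r:=(-r,r)^{d-1}$. For a unit vector $\nu$ we let $U_{r,\nu}(x):=x+R_\nu U_r$, where $R_\nu$ is a fixed orthogonal matrix with $R_\nu\ed=\nu$ and $R_{-\nu}=-R_\nu$. The Lebesgue measure, the characteristic function, the reduced boundary and the perimeter of a set $P$ are denoted by $|P|$, $\chi_P$, $\p^*P$ and $\Per(P)$. By a \emph{rectifiable set} we mean a countably $\hd$-rectifiable Borel set of finite $\hd$-measure, and inclusions between such sets are understood up to $\hd$-negligible sets. Unless otherwise stated, $C$ denotes a constant depending only on $d$.

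We refer to \cite{AFP:2000} for $BV$ functions and to \cite{ACD:1997} for functions of bounded deformation. The space $SBD^2(O)$ consists of the fields $v\in L^1(O;\R^d)$ whose symmetrized distributional gradient is a finite measure of the form
$$
e(v)\,dx+[v]\odot\nu_v\,\hd\res J_v,\qquad\text{with }e(v)\in L^2,\quad\hd(J_v)<\infty .
$$
Here $[v]:=v^+-v^-$, and $v^+$ is the trace on the side to which $\nu_v$ points. The singular part of $\Div v$ is the measure
$$
\Div^jv:=[v]\cdot\nu_v\,\hd\res J_v .
$$
It depends linearly on $v$, it satisfies $\Div^j(\phi v)=\phi\Div^jv$ for Lipschitz $\phi$, and condition \eqref{noninter} reads $\Div^jv\ge0$. A \emph{rigid displacement} is an affine map with skew-symmetric gradient.

\subsection{The model}
Let $\Omega\subset\Omega'\subset\R^d$ be bounded open sets and let $M>0$. It is convenient to subtract the boundary datum and to treat its strain as a mismatch strain. The \emph{admissible displacements} then form the convex set
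$$
\cK:=\big\{v\in SBD^2(\Omega'):\ v=0\text{ a.e.\ in }\Omega'\setminus\Omega,\quad|v|\le M,\quad\Div^jv\ge0\big\},
$$
and the \emph{admissible configurations} are
$$
\cC:=\big\{(\Gamma,v):\ \Gamma\subset\Omega'\cap\cl\Omega\text{ rectifiable},\quad v\in\cK,\quad J_v\subset\Gamma\big\}.
$$
For $F\in L^2(\Omega;\msym)$ we write $\|F\|^2:=\int_\Omega\CC F:F\,dx$. Given a time-dependent \emph{mismatch strain} $E_0$, the elastic and the total energy are
$$
\cW(t,v):=\|e(v)-E_0(t)\|^2,\qquad\cF(t,\Gamma,v):=\cW(t,v)+\hd(\Gamma).
$$

\begin{definition}[\textbf{Quasistatic evolution}]
A configuration $(\Gamma,v)\in\cC$ is \emph{stable at time $t$} if
\begin{equation}\label{stable}
\cW(t,v)\le\cW(t,w)+\hd(J_w\setminus\Gamma)\qquad\text{for every }w\in\cK .
\end{equation}
A map $t\in[0,T]\mapsto(\Gamma(t),v(t))\in\cC$ is a \emph{quasistatic evolution} if
\begin{itemize}
\item[--] $\Gamma(s)\subset\Gamma(t)$ for $s\le t$;
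\item[--] $(\Gamma(t),v(t))$ is stable at time $t$ for every $t$;
\item[--] $\tau\mapsto\p_t\cW(\tau,v(\tau))$ is integrable and, for every $t$,
\begin{equation}\label{balance}
\cF(t,\Gamma(t),v(t))=\cF(0,\Gamma(0),v(0))+\int_0^t\p_t\cW(\tau,v(\tau))\,d\tau .
\end{equation}
\end{itemize}
\end{definition}

The next notion singles out the sequences of cracks to which jumps can be transferred.

\begin{definition}[\textbf{Simple covering}]\label{def:simple}
Let $\{\Gamma_n\}$ be rectifiable subsets of $\Omega'\cap\cl\Omega$ and let $\delta>0$. A point $x\in\Omega'$ is \emph{$\delta$-simple with normal $\nu$} if there exist $v_n,v\in\cK$ such that $J_{v_n}\subset\Gamma_n$, $v_n\to v$ in $L^1$, $x\in J_v$, $\nu_v(x)=\pm\nu$, and
$$
\limsup_{r\to0}\limsup_{n\to\infty}\frac{\hd(J_{v_n}\cap U_{r,\nu}(x))}{(2r)^{d-1}}\le1+\delta,\qquad
\lim_{r\to0}\limsup_{n\to\infty}\frac1{r^{d-2}}\int_{U_{r,\nu}(x)}|e(v_n)|^2=0 .
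$$
A rectifiable set $\Gamma$ is \emph{simply covered} by $\{\Gamma_n\}$ if, for every $\delta>0$, $\hd$-a.e.\ $x\in\Gamma$ is $\delta$-simple with normal $\nu_\Gamma(x)$.
\end{definition}

The sequence $\{v_n\}$ may depend on $x$ and $\delta$, and no bound is required on the area of $\Gamma_n$ itself.

\subsection{Applications}
The model covers the following situations.
\begin{itemize}
\item[--] \emph{Boundary loads.} Take $E_0(t):=-e(g(t))$ and $u(t):=v(t)+g(t)$. Since $g(t)$ has no jumps, Theorem \ref{teo:existence} below gives the Main Theorem.
\item[--] \emph{Thermal and drying cracks.} Take $E_0(t,x):=\vartheta(t,x)\,{\rm Id}$ for a given expansion field $\vartheta$. The choice $\Omega'=\Omega$ corresponds to a traction-free boundary.
\item[--] \emph{Strained films on a rigid substrate.} Here $\Omega'\setminus\Omega$ is the substrate and $E_0$ is the lattice mismatch. The set $\Gamma(t)\cap\p\Omega$ is the delamination region, where the constraint prevents the film from entering the substrate.
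\end{itemize}

\subsection{Main results}\label{subsec:results}
We work under the following assumptions:
\begin{itemize}
\item[(H1)] $\hd$-a.e.\ point of $\Omega'\cap\p\Omega$ has a neighborhood in which $\Omega$ is, in suitable coordinates, the open epigraph of a $C^1$ function;
\item[(H2)] $\CC\in L^\infty(\Omega)$ is symmetric and $\CC(x)F:F\ge c|F|^2$ for some $c>0$ and all $F\in\msym$;
\item[(H3)] $E_0\in W^{1,1}(0,T;L^2(\Omega;\msym))$.
\end{itemize}

\begin{theorem}[\textbf{Existence}]\label{teo:existence}
Assume {\rm(H1)-(H3)} and let $(\Gamma_0,v_0)\in\cC$ be stable at time $0$. Then there exists a quasistatic evolution with $(\Gamma(0),v(0))=(\Gamma_0,v_0)$. Moreover, it is the limit of a subsequence of the time-discrete evolutions $(\Gamma_n,v_n)$ defined in \eqref{scheme}, in the sense that
\begin{equation}\label{convergence}
v_n(t)\to v(t)\ \text{ and }\ e(v_n(t))\to e(v(t))\ \text{ in }L^2,\qquad\hd(\Gamma_n(t))\to\hd(\Gamma(t))
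\end{equation}
whenever $t/T$ is a dyadic rational.
\end{theorem}

Stable initial data are obtained from any rectifiable $\Gamma\subset\Omega'\cap\cl\Omega$ by taking a minimizer $v_0$ of $\cW(0,w)+\hd(J_w\setminus\Gamma)$ in $\cK$ and setting $\Gamma_0:=\Gamma\cup J_{v_0}$. The main ingredient in the proof of Theorem \ref{teo:existence} is the following result.

\begin{theorem}[\textbf{Jump transfer without interpenetration}]\label{teo:transfer}
Assume {\rm(H1)}. Let $\Gamma_0$, $\Gamma$ and $\Gamma_n$, $n\ge1$, be rectifiable subsets of $\Omega'\cap\cl\Omega$ such that $\Gamma_0\subset\Gamma_n$ for all $n$ and $\Gamma\setminus\Gamma_0$ is simply covered by $\{\Gamma_n\}$. Then for every $w\in\cK$ there exist $w_n\in\cK$ such that $e(w_n)\to e(w)$ in $L^2$ and
$$
\limsup_{n\to\infty}\hd(J_{w_n}\setminus\Gamma_n)\le\hd(J_w\setminus\Gamma).
$$
\end{theorem}

\begin{remark}\label{rem:sawtooth}
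The bound $1+\delta$ in Definition \ref{def:simple} cannot be dropped. Let $d=2$ and let $\Gamma_n$ be sawtooth graphs with the orthogonal normals $\nu_\pm:=(\pm1,1)/\sqrt2$, converging to a horizontal segment $\Gamma$. For $w_n\in\cK$ both quantities $([w_n]\cdot\nu_\pm)(\nu_{w_n}\cdot\nu_\pm)$ are non-negative on $\Gamma_n$. They are the densities of the singular parts of $\p_{\nu_\pm}(w_n\cdot\nu_\pm)$. Hence, if $w_n\to w$ with bounded strains and $\cH^1(J_{w_n}\setminus\Gamma_n)\to0$, then $[w]\cdot\nu_\pm\ge0$ on $\Gamma$. A purely tangential jump on $\Gamma$ therefore cannot be approximated.
\end{remark}

\section{Flat sheets}\label{sec:sheets}

The aim of this section is to show that near a simple point the approximating cracks contain most of a graph of small slope.

\begin{proposition}[\textbf{Flat sheets}]\label{prop:sheet}
Let $\delta,\lambda,\sigma\in(0,1)$ and let the origin be $\delta$-simple for $\{\Gamma_n\}$ with normal $\ed$. Then for every sufficiently small $r$, and for all $n$ large enough depending on $r$, there exists a $\lambda$-Lipschitz function $f_n:U'_r\to[-\sigma r,\sigma r]$ such that
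$$
\big|\{x'\in U'_r:\ (x',f_n(x'))\notin\Gamma_n\}\big|\le C\lambda^{-1}\sqrt\delta\,r^{d-1}.
$$
\end{proposition}

It will be important that $C$ does not depend on the size of the jump in Definition \ref{def:simple}. The proof rests on the next lemma.

\begin{lemma}[\textbf{Separation}]\label{lem:separation}
Let $z_l\in SBD^2(U_2)$ be such that $\sup_l\hd(J_{z_l})<\infty$, $e(z_l)\to0$ in $L^2$, and
$$
z_l\to b^+\chi_{\{x_d>0\}}+b^-\chi_{\{x_d<0\}}\quad\text{in }L^1
$$
for two vectors $b^+\ne b^-$. Then there exist sets $P_l\subset U_1$ of finite perimeter such that
\begin{equation}\label{separation}
\big|P_l\,\triangle\,(U_1\cap\{x_d<0\})\big|+\hd(U_1\cap\p^*P_l\setminus J_{z_l})\to0 .
\end{equation}
\end{lemma}

\begin{proof}
In this proof $C$ may also depend on $\sup_l\hd(J_{z_l})$. By a diagonal argument it suffices to fix a small $\eps>0$ and to make the left-hand side of \eqref{separation} less than $C\eps$ for large $l$. Choose positive numbers $\tau_l\to0$ with $e(z_l)/\tau_l\to0$ in $L^2$, and set
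$$
u:=z_l/\tau_l,\qquad\mu:=\hd\res J_u+|e(u)|^2dx .
$$
We take $l$ so large that $\int|e(u)|^2\le\eps$. For $k\ge0$ we define
$$
n_k:=(k+\eps^{-1})^2,\qquad K_k:=n_k^{6d+2},\qquad\rho_0:=\eps,\qquad\rho_{k+1}:=\rho_k/K_k ,
$$
so that $\sum_kn_k^{-1}\le2\eps$ and $n_{k+1}\le2n_k$.

\smallskip
{\it Step 1: local rigid displacements.} We call a ball $B_r(x)$, with $x\in U_1$ and $r\le\eps$, \emph{good} if $\mu(B_r(x))\le\theta r^{d-1}$ and \emph{bad} otherwise, where $\theta=\theta(d)$ is small. By Theorem \ref{teo:ccs} and Chebyshev's inequality, to each good ball we can associate a rigid displacement $a$ with $|u-a|\le\sqrt r$ outside a subset of measure at most $C\theta r^d$. Let $B_r(x)$ and $B_{r'}(y)$ be good, with $|x-y|\le r$ and $r/2\le r'\le r$. If $\theta$ is small enough, their rigid displacements $a$ and $a'$ differ by at most $2\sqrt r$ on half of the intersection. Since they are affine,
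\begin{equation}\label{neighbors}
|a(z)-a'(z)|\le Cr^{-1/2}(r+|z-x|)\qquad\text{for all }z\in\R^d .
\end{equation}

Let $Y_k$ be the set of centers of the bad balls of radius $\rho_k$, and let $O_k$ be the union of all bad balls of radius at most $\rho_k$. The set $Y_k$ is covered by $C\rho_k^{1-d}$ balls of radius $2\rho_k$. By the Vitali covering lemma, for every Borel set $V$,
\begin{equation}\label{volume_bad}
|O_k\cap V|\le C\rho_k\,\mu(\{\dist(\cdot,V)<2\rho_k\}).
\end{equation}
We divide $U_1\setminus Y_k$ into \emph{cells} by a grid of cubes of diameter $\rho_k$, and we mark a point in each non-empty cell. For $x\in U_1\setminus Y_k$ we denote by $a^k_x$ the rigid displacement of the ball of radius $\rho_k$ centered at the marked point of the cell of $x$.

Chaining \eqref{neighbors} gives two estimates. If $x$ and $y$ are joined in $U_1\setminus Y_k$ by a curve of length $\ell$, then
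\begin{equation}\label{chain}
|a^k_x(z)-a^k_y(z)|\le C\rho_k^{-3/2}(\rho_k+\ell+|z-x|)^2 .
\end{equation}
If $x\in U_1\setminus O_k$, then all balls centered at $x$ of radius at most $\rho_k$ are good, and thus
\begin{equation}\label{descent}
|a^k_x(z)-a^{k+1}_x(z)|\le C\rho_{k+1}^{-1/2}(\rho_k+|z-x|).
\end{equation}

\smallskip
{\it Step 2: hinges.} Consider the ordered pairs of cells of generation $k$ which both meet $B_{n_k\rho_k}(y)$ for some $y\in Y_k$. There are at most $Cn_k^{2d}\rho_k^{1-d}$ of them. For such a pair let $b$ be the difference of the two rigid displacements, and let $B$ be the ball of radius $2n_k\rho_k$ centered at the marked point of the first cell. The \emph{hinge} of the pair is
$$
H:=\Big\{z\in B:\ |b(z)|<n_k^{-3d}\sup_B|b|\Big\}.
$$
Set $t_k:=n_k^{1-3d}\rho_k$ and let $|\nabla b|$ be the operator norm. If $z_0\in H$, then $0<\sup_B|b|\le8n_k\rho_k|\nabla b|$, so that $|\nabla b\,(z-z_0)|\le16t_k|\nabla b|$ for every $z\in H$. The largest singular value of a skew-symmetric matrix is at least double. Hence $H$ lies within distance $16t_k$ from an affine subspace of codimension two. Consequently, the union $N_k$ of the open $t_k$-neighborhoods of all hinges of generation $k$ satisfies
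\begin{equation}\label{volume_hinges}
|N_k|\le Cn_k^{2d}\rho_k^{1-d}\,t_k^2\,(n_k\rho_k)^{d-2}=Ct_k/n_k .
\end{equation}
The set $Z:=O_0\cup\bigcup_kN_k$ has measure at most $C\eps$. For $m\ge1$ we introduce the weight
$$
\psi_m:=\eps+\frac{\chi_{O_m}}{\rho_m}+\sum_{k=0}^m\Big(\frac{\chi_{O_k}}{n_k\rho_k}+\frac{\chi_{N_k}}{t_k}\Big).
$$

\smallskip
{\it Step 3: there is $C_\eps$, independent of $l$ and $m$, such that if $x,y\in U_1\setminus Z$ are joined in $U_1$ by a rectifiable curve $\gamma$ with $\int_\gamma\psi_m<1$, then}
\begin{equation}\label{light_curves}
\sup_{U_1}|a^0_x-a^0_y|\le C_\eps .
\end{equation}

We parametrize $\gamma$ by arclength. Its length is less than $1/\eps$. It meets no hinge of generation $k\le m$, because it would otherwise travel a length $t_k$ in $N_k$. For $k\le m$ we call \emph{$k$-run} a connected component of $\gamma^{-1}(O_k)$ whose image meets $Y_k$. A $k$-run is an open interval of length at least $\rho_k$, and the total length of the $k$-runs is less than $n_k\rho_k$. So there are at most $n_k$ of them, and the weight $\omega(I):=\int_I\psi_m\circ\gamma$ of each lies in $[1/n_k,1)$. There are no $m$-runs. Since $O_{k+1}\subset O_k$, a $(k+1)$-run which meets a $k$-run is contained in it.

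For a $k$-run $I=(s,t)$ the cells of $\gamma(s)$ and $\gamma(t)$ form one of the pairs of Step 2. We denote by $b_I=a^k_{\gamma(s)}-a^k_{\gamma(t)}$ and $B_I\supset\gamma(\cl I)$ the corresponding map and ball. We claim that
\begin{equation}\label{gap}
G(I):=\rho_k^{-1/2}\sup_{B_I}|b_I|\le\big(n_k^2\,\omega(I)\big)^{p_k},\qquad p_k:=(6d+3)\log_2n_k .
\end{equation}

We argue by downward induction on $k$, the case $k=m$ being empty. Write $n=n_k$ and $K=K_k$. Let $I_1,\dots,I_h$, with $0\le h\le2n$, be the $(k+1)$-runs contained in $I$, where $I_1$ has the largest weight. On the rest of $\cl I$ the curve avoids $Y_{k+1}$. We apply \eqref{descent} at the two ends of $I$, and \eqref{chain} with $k+1$ on the $h+1$ remaining arcs, to get
$$
\sup_{B_I}\Big|b_I-\sum_{i=1}^hb_{I_i}\Big|\le Cn^3K^{3/2}\rho_k^{1/2}.
$$
The ball $B_I$ is contained in the dilation of $B_{I_i}$ by a factor $CK$, and hence
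$$
\sup_{B_I}|b_{I_i}|\le CK^{1/2}\rho_k^{1/2}G(I_i).
$$
At a point $z\in\gamma(I_1)$ we have the better bound $|b_{I_1}(z)|\le K^{-1/2}\rho_k^{1/2}G(I_1)$. Since $z$ does not belong to the hinge of $I$, also $\sup_{B_I}|b_I|\le n^{3d}|b_I(z)|$. Recalling that $K^{1/2}=n^{3d+1}$, we obtain
\begin{equation}\label{recursion}
G(I)\le n^{-1}G(I_1)+Cn^{6d+2}\max_{i\ge2}G(I_i)+Cn^{12d+6}.
\end{equation}
Here terms referring to missing runs are omitted, and for $h=0$ we take any $z\in\gamma(I)$.

Let $X$ be the right-hand side of \eqref{gap}. If $\eps$ is small, then $n_{k+1}^{2p_{k+1}}\le2n_k^{2p_k}$ for all $k$, and $X\ge n^{p_k}\ge n^{12d+7}$. As $\omega(I_i)<1$ and $p_{k+1}\ge p_k$, the induction hypothesis gives $G(I_i)\le2(n^2\omega(I_i))^{p_k}$. Thus $G(I_1)\le2X$. For $i\ge2$ we have $\omega(I_i)\le\omega(I)/2$, so that $G(I_i)\le2n^{-6d-3}X$. Now \eqref{recursion} yields $G(I)\le CX/n\le X$, which proves \eqref{gap}.

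Estimate \eqref{light_curves} follows by using \eqref{gap} on the $0$-runs and \eqref{chain} on the remaining arcs.

\smallskip
{\it Step 4: the cut.} Let $A^\pm:=\{x\in U_1\setminus Z:\ \pm x_d>2\eps\}$. For $x\in A^\pm$ the affine map $\tau_la^0_x$ differs from $z_l$ by at most $\tau_l$ on most of a ball of radius $\eps$ contained in $\{\pm x_d>0\}$. Hence $\sup_{U_1}|\tau_la^0_x-b^\pm|\to0$ as $l\to\infty$, uniformly in $x\in A^\pm$. Since $b^+\ne b^-$ and $\tau_l\to0$, Step 3 shows that for large $l$, and for all $m$, every curve from $A^-$ to $A^+$ satisfies $\int_\gamma\psi_m\ge1$.

Let $\Phi_m(x)$ be the minimum of $1$ and of the infimum of $\int_\gamma\psi_m$ over the curves joining $A^-$ to $x$ in $U_1$. Then $\Phi_m$ is Lipschitz, $|\nabla\Phi_m|\le\psi_m$ a.e., $\Phi_m=0$ on $A^-$, and $\Phi_m=1$ on $A^+$. By \eqref{volume_bad} and \eqref{volume_hinges}, a subsequence converges in $L^1$ as $m\to\infty$ to a function $\Phi\in BV(U_1)$ with $|D\Phi|(V)\le C\eps+C\mu(V)$ for every open $V\subset U_1$. By the outer regularity of $\mu$,
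$$
|D\Phi|(U_1\setminus J_u)\le C\eps+C\mu(U_1\setminus J_u)\le C\eps .
$$
The coarea formula provides $t\in(0,1)$ such that $P_l:=\{\Phi<t\}$ has finite perimeter and $\hd(U_1\cap\p^*P_l\setminus J_u)\le C\eps$. Up to null sets $P_l$ contains $A^-$ and does not meet $A^+$, which gives the volume estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sheet}]
Let $v_n$ and $v$ be as in Definition \ref{def:simple}, and suppose that the assertion fails. Then there are $r_l\to0$ such that for each $l$ it fails for infinitely many $n$. We choose among these an index $n_l$ so large that $z_l:=v_{n_l}(r_l\,\cdot)$ satisfies the assumptions of Lemma \ref{lem:separation} with $b^\pm=v^\pm(0)$, and that $\limsup_l\hd(J_{z_l}\cap U_1)\le(1+\delta)2^{d-1}$. Let $P_l$ be given by that lemma, and let $S_l:=U_1\cap\p^*P_l$, with normal $\nu=(\nu',\nu_d)$.

For $x'\in U'_1$ let $N_l(x')$ be the number of points of $S_l$ above $x'$, and set
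$$
h_l(x'):=\int_{-1}^1\chi_{P_l}(x',x_d)\,dx_d-1 .
$$
By \eqref{separation}, $h_l\to0$ in $L^1$. Since $|h_l|=1$ a.e.\ on $\{N_l=0\}$, the measure of this set tends to zero. Thus for large $l$
$$
(1-\delta)2^{d-1}\le|\{N_l\ge1\}|\le\int_{U'_1}N_l\,dx'=\int_{S_l}|\nu_d|\,d\hd\le\hd(S_l)\le(1+2\delta)2^{d-1}.
$$
It follows that $|\{N_l\ne1\}|\le C\delta$. Using $|\nu'|^2\le2(1-|\nu_d|)$, we also get
$$
|Dh_l|(U'_1)\le\int_{S_l}|\nu'|\,d\hd\le C\sqrt\delta .
$$

For a.e.\ $x'$ with $N_l(x')=1$ the vertical section of $P_l$ is an interval with one endpoint at $-1$ or at $1$. By \eqref{separation} the second case occurs on a set of vanishing measure, and in the first case $(x',h_l(x'))\in S_l$. Hence, again by \eqref{separation}, for large $l$ we have $(x',h_l(x'))\in J_{z_l}$ and $|h_l(x')|\le\sigma$ outside a set of measure $C\delta$.

By the Lipschitz approximation of $BV$ functions \cite[Theorem 5.34]{AFP:2000}, $h_l$ agrees with a $\lambda$-Lipschitz function outside a set of measure $C\lambda^{-1}\sqrt\delta$. Truncating this function at $\pm\sigma$ and scaling back, we find that the assertion holds for $(r_l,n_l)$, a contradiction.
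\end{proof}

\section{Jump transfer}\label{sec:transfer}

This section is devoted to Theorem \ref{teo:transfer}. The essential point is that a strictly open crack can be moved, inside a small cube, to any nearby graph of small slope.

Let $w\in\cK$, $\alpha\in(0,M)$, and suppose that $0\in\Omega'$. Let $A=\{x_d>f(x')\}$, with $f\in C^1$, $f(0)=0$ and $\nabla f(0)=0$. We assume that:
\begin{itemize}
\item[(a1)] either $0\in\Omega$, or $\Omega=A$ near the origin (the \emph{boundary case});
\item[(a2)] $|w|\le M-\alpha$ and $\Div^jw\ge\alpha\,\hd\res\p A$ near the origin;
\item[(a3)] $0\in J_w$, $\nu_w(0)=\ed$, and $[w](0)\cdot\ed\ge\alpha$;
\item[(a4)] $\int_{U_r}|e(w)|^2dx+\hd(U_r\cap J_w\setminus\p A)=o(r^{d-1})$ as $r\to0$.
\end{itemize}

\begin{proposition}[\textbf{Local transfer}]\label{prop:local}
Assume {\rm(a1)-(a4)} and let $\eps\in(0,\frac14)$. Then the following holds for every sufficiently small $r$. Let $h:U'_r\to\R$ be a Lipschitz function with
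\begin{equation}\label{new_graph}
|\nabla h|\le\frac\alpha{8M},\qquad|h|\le\frac{\eps r}2,\qquad h=f\ \text{ outside }U'_{(1-2\eps)r},
\end{equation}
and with $h\ge f$ in the boundary case. Then there exists $\tilde w\in\cK$, equal to $w$ outside a compact subset of $U_r$, such that
\begin{equation}\label{local_cost}
\int_{U_r}|e(\tilde w)-e(w)|^2dx+\hd\big(U_r\cap J_{\tilde w}\setminus{\rm graph}(h)\big)\le\eps r^{d-1}.
\end{equation}
\end{proposition}

We first construct the channels that remove an overlap. The field $p$ below is piecewise constant, so it stores no elastic energy. It satisfies \eqref{noninter} and opens a gap of width at least one on a prescribed flat set.

\begin{lemma}[\textbf{Drainage}]\label{lem:drain}
Let $G\subset\R^{d-1}$ be an open cube with center $c$ and side $s\le1$. Let $F\subset G$ satisfy $|F|\le2^{-d}|G|$ and have finite perimeter $\theta$ in $G$. Then there exists $p\in SBV_{\rm loc}(\R^d;\R^d)$ with $\nabla p=0$ a.e.\ and $|p|\le C$, such that
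$$
\Div p\ge\hd\res(F\times\{0\}),\qquad\hd(J_p\cap\{x_d<4\})\le C\theta,
$$
and $p=0$ outside $\big(G\times[0,2s]\big)\cup\big(G^*\times[0,\infty)\big)$, where $G^*\subset G$ is a cube centered at $c$ with $|G^*|\le2^d|F|$.
\end{lemma}

\begin{proof}
We may assume $|F|>0$. We write $\ell(Q)$ for the side of a cube $Q$.

\smallskip
{\it Step 1: covering of $F$.} We call \emph{leaves} the maximal dyadic subcubes $q$ of $G$ with $|F\cap q|>2^{-d}|q|$. They are disjoint, their union $\hat F$ contains almost all of $F$, and $|\hat F|\le2^d|F|$. By maximality $|F\cap q|\le|q|/2$. The relative isoperimetric inequality in each leaf then gives the boxing inequality (compare \cite{Gu:1960})
\begin{equation}\label{boxing}
\sum_q\ell(q)^{d-2}\le C\theta .
\end{equation}
For every dyadic cube $Q\subset G$ containing a leaf, let $Q^*$ be the cube concentric with $Q$ and of measure $|Q\cap\hat F|$. Then $q^*=q$ for leaves, and by subadditivity
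\begin{equation}\label{subadditive}
\ell(Q^*)^{d-2}=\Big(\sum_{q\subset Q}\ell(q)^{d-1}\Big)^{\frac{d-2}{d-1}}\le\sum_{q\subset Q}\ell(q)^{d-2}.
\end{equation}

\smallskip
{\it Step 2: an elementary channel.} In the $(x_1,x_d)$-plane consider a trapezoid with horizontal bases $I$ and $I'$, and divide it by a diagonal. Let $\Psi$ be the continuous function which is affine on the two triangles, vanishes at the left vertices, and equals $1$ at the right ones. The field $(-\p_d\Psi,\p_1\Psi)$ is constant on each triangle and parallel to the lateral side of that triangle. Its vertical component is $1/|I|$ in one triangle and $1/|I'|$ in the other, and its normal component is continuous across the diagonal. After extension by zero, its divergence is the uniform probability measure on the lower base minus the one on the upper base.

We take the product with a box in the remaining variables, and we use such a channel successively for $x_1,\dots,x_{d-1}$, in $d-1$ slabs of equal height. In this way, if $R$ is a child of $Q$ containing a leaf, we obtain a piecewise constant field $p_R$ supported in $\cl Q\times[\ell(Q),2\ell(Q)]$ with
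$$
\Div p_R=\hd\res\big(R^*\times\{2\ell(R)\}\big)-\frac{|R^*|}{|Q^*|}\,\hd\res\big(Q^*\times\{2\ell(Q)\}\big).
$$
The horizontal sections only grow from one slab to the next, and the lateral sides have bounded inclination to the vertical. Hence $|p_R|\le C$. The jump set of $p_R$ lies on a bounded number of faces, each of area at most $C\ell(Q)\ell(Q^*)^{d-2}$.

\smallskip
{\it Step 3: the tree.} We set
$$
p:=\sum_q\chi_{q\times(0,2\ell(q))}\,\ed+\sum_Rp_R+\chi_{G^*\times(2s,\infty)}\,\ed .
$$
The boxes $q\times(0,2\ell(q))$, and the boxes $Q\times(\ell(Q),2\ell(Q))$ with $Q$ strictly containing a leaf, are pairwise disjoint. Thus $|p|\le C$. By \eqref{boxing} and \eqref{subadditive}, the channels $p_R$ of generation $j$ have jump sets of total area at most $C2^{-j}s\theta$. The vertical columns contribute at most $C\theta$ in $\{x_d<4\}$. Therefore the series converges in $BV_{\rm loc}$ to an $SBV$ field with $\nabla p=0$ and with the required bound on $J_p$.

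In the partial sum up to generation $j$ the divergences telescope. What remains is $\hd\res(q\times\{0\})$, summed over the leaves of generation at most $j$, and a measure whose mass is the total volume of the other leaves. Letting $j\to\infty$ we get $\Div p=\hd\res(\hat F\times\{0\})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We rescale $U_r$ to $U_1$, leaving the values of $w$ and the notation unchanged. All the quantities $o(\cdot)$ refer to $r\to0$ and are uniform with respect to $h$. Set $D^+:=U_1\cap A$ and $D^-:=U_1\setminus\cl A$. After rescaling $f\to0$ in $C^1$, so that these domains are uniformly Lipschitz. By (a3) and (a4),
$$
\int_{D^\pm}|w-w^\pm(0)|\,dx=o(1),\qquad\int_{U_1}|e(w)|^2dx=o(r),\qquad\hd(J_w\cap D^\pm)=o(1).
$$
Let $A':=U_1\cap\{x_d>h(x')\}$ and $\Sigma:={\rm graph}(h)$. To prove \eqref{local_cost} it suffices to construct $\tilde w$ with
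\begin{equation}\label{goal}
\int_{U_1}|e(\tilde w)|^2dx=o(r),\qquad\hd(U_1\cap J_{\tilde w}\setminus\Sigma)=o(1).
\end{equation}

\smallskip
{\it Step 1: reduction to two rigid displacements.} Theorem \ref{teo:ccs} provides sets $\omega^\pm\subset D^\pm$ of perimeter $o(1)$, fields $y^\pm\in H^1(D^\pm;\R^d)$ equal to $w$ outside $\omega^\pm$, and rigid displacements $a^\pm$ with
$$
\|y^\pm-a^\pm\|^2_{H^1(D^\pm)}=o(r).
$$
In the boundary case we take $\omega^-=\emptyset$ and $y^-=a^-=0$. The affine maps $a^\pm$ converge to $w^\pm(0)$ in measure on the half cubes, and hence uniformly on $U_1$.

By the coarea formula and the trace inequality there is $\beta\in(\frac\alpha{16},\frac\alpha8)$ such that the sets $\{|y^\pm-a^\pm|>\beta\}\subset D^\pm$ have perimeter $o(1)$. Let $\omega$ be their union with $\omega^+\cup\omega^-$, so that $|\omega|+\Per(\omega)=o(1)$. Let $\pi$ be the projection of $\R^d$ onto the closed ball of radius $\beta$, and let $\zeta\in C_c^\infty(U_1;[0,1])$ be equal to $1$ on $U_{1-\eps/4}$. The field
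$$
\hat w:=w+\zeta\,\pi(a^\pm-y^\pm)\qquad\text{in }D^\pm
$$
has the same jumps as $w$ in $D^\pm$, and its jump on $\p A$ differs from that of $w$ by at most $2\beta$. Thus $\int_{U_1}|e(\hat w)|^2=o(r)$, and in $U_1$
\begin{equation}\label{hat_w}
|\hat w|\le M-\frac\alpha2,\qquad\Div^j\hat w\ge\frac\alpha2\,\hd\res\p A,\qquad\hat w=a^\pm\ \text{ in }U_{1-\eps/4}\cap D^\pm\setminus\omega .
\end{equation}

\smallskip
{\it Step 2: the cuts.} Let $k$ be an integer, to be fixed in Step 4 in terms of $d$ and $M/\alpha$. We divide $(1-\eps,1-\eps/2)$ into $k$ disjoint open intervals $T_1,\dots,T_k$ of equal length. Let $\varrho(x):=|x'|_\infty+|x_d|$. The boundary of the double pyramid $\{\varrho<t\}$ has $4(d-1)$ faces, each contained in a hyperplane $\{x_d=\varphi(x')\}$ with $|\nabla\varphi|=1$.

By slicing, we can choose $t_i$ in the middle third of $T_i$ so that $L_i:=\{\varrho<t_i\}$ has the following properties:
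\begin{itemize}
\item[--] for every face of $L_i$, the set $F_\varphi:=\{x':\ (x',\varphi(x'))\in\omega\}$ has measure and perimeter $o(1)$ in $\R^{d-1}$;
\item[--] both traces of $\hat w$ are equal to $a^\pm$ at $\hd$-a.e.\ point of $\p L_i\cap D^\pm\setminus\omega$.
\end{itemize}
By \eqref{new_graph}, for small $r$ the sets $A'$ and $D^+$ differ only in a compact subset of $L_i$. We define
$$
w_i:=\begin{cases}a^+&\text{in }L_i\cap A',\\ a^-&\text{in }L_i\setminus A',\\ \hat w&\text{outside }L_i .\end{cases}
$$
The upward normal $\nu$ of $\Sigma$ satisfies $|\nu-\ed|\le\alpha/(8M)$. By (a3) it follows that $(a^+-a^-)\cdot\nu\ge\frac34\alpha-o(1)$ on $\Sigma$. Together with \eqref{hat_w} this gives, in $U_1$ and for small $r$,
\begin{equation}\label{w_i}
|w_i|\le M-\frac\alpha2,\qquad\Div^jw_i\ge\frac\alpha2\,\hd\res\Sigma-2M\,\hd\res(\p L_i\cap\omega).
\end{equation}
Moreover, each $w_i$ satisfies \eqref{goal}.

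\smallskip
{\it Step 3: removal of the overlap.} We fix $s>0$, small with respect to $\eps/k$ and independent of $r$. We also fix $k$ grids of cubes of side $s$ in $\R^{d-1}$, translated so that no two grids have a cube center in common.

Consider a face of $L_i$ and a cube $G$ of the $i$-th grid which meets the projection of this face. For small $r$, Lemma \ref{lem:drain} applies to $F_\varphi\cap G$ and yields a field $p$. We push it forward by the volume-preserving affine maps $\Theta_\pm(x):=(x',\varphi(x')\pm x_d)$, that is, we consider $(\nabla\Theta_\pm\,p)\circ\Theta_\pm^{-1}$. The divergence of this field is the image of the measure $\Div p$ under $\Theta_\pm$. Summing over all cubes and faces we obtain two fields, $p_i^+$ flowing upwards and $p_i^-$ flowing downwards, such that
$$
\nabla p_i^\pm=0,\qquad|p_i^\pm|\le C,\qquad\Div p_i^\pm\ge\frac1{\sqrt2}\,\hd\res(\p L_i\cap\omega),\qquad\hd(U_1\cap J_{p_i^\pm})=o(1).
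$$
The constant $C$ does not depend on $s$, because for a given face different cubes give fields with essentially disjoint supports.

We stop the channels where they reach $\Sigma$, and set
$$
p_i:=4M\big(\chi_{A'}\,p_i^-+\chi_{U_1\setminus A'}\,p_i^+\big).
$$
In the boundary case we omit the second term. This is possible since then $\p L_i\cap\omega\subset A'$. For small $s$ the support of $p_i$ is a compact subset of $U_1$. The slope of $\Sigma$ is less than $1$, so $\hd(\Sigma\cap\p L_i)=0$, and we have
\begin{equation}\label{p_i}
\Div p_i\ge2M\,\hd\res(\p L_i\cap\omega)\qquad\text{in }U_1\setminus\Sigma .
\end{equation}

The support of $p_i$ consists of two parts. The first lies within distance $Cs$ from $\p L_i$, and therefore in the layer $\{\varrho\in T_i\}$. The second lies in finitely many vertical columns, which shrink as $r\to0$ to lines through cube centers of the $i$-th grid. The layers are pairwise disjoint, and for small $r$ so are the columns. Thus every point belongs to at most two supports, and
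\begin{equation}\label{overlap}
\Big|\sum_{i=1}^kp_i\Big|\le C_0M,\qquad\text{with $C_0$ depending only on $d$.}
\end{equation}

\smallskip
{\it Step 4: averaging.} We take $k\ge4C_0M/\alpha$ and define
$$
\tilde w:=\frac1k\sum_{i=1}^k(w_i+p_i).
$$
By \eqref{w_i} and \eqref{overlap}, $|\tilde w|\le M$. By \eqref{w_i} and \eqref{p_i}, $\Div^j\tilde w\ge0$ in $U_1\setminus\Sigma$. On $\Sigma$ the density of $\Div^j\tilde w$ is at least $\alpha/2-2C_0M/k\ge0$. In the boundary case $A'\subset A$, so that $\tilde w=0$ in $U_1\setminus A$. Finally, $\tilde w=w$ near $\p U_1$, and \eqref{goal} holds because $k$ and $s$ do not depend on $r$. Scaling back, we obtain the required element of $\cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:transfer}]
Fix $\eps\in(0,\frac14)$ and set $\Lambda:=1+\hd(J_w)$. By a diagonal argument it is enough to find, for all large $n$, a field $w_n\in\cK$ with
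\begin{equation}\label{approximate}
\int_{\Omega'}|e(w_n)-e(w)|^2dx\le C\Lambda\eps,\qquad\hd(J_{w_n}\setminus\Gamma_n)\le\hd(J_w\setminus\Gamma)+C\Lambda\eps .
\end{equation}

\smallskip
{\it Step 1: opening of the crack.} By rectifiability and (H1), the set $J_w\cap\Gamma\setminus\Gamma_0$ contains finitely many disjoint compact sets $S_j$ whose union $S$ exhausts it up to measure $\eps$, and which have the following property. Each $S_j$ lies on the boundary of an open $C^1$ epigraph $A_j$ in some unit direction $\xi_j$, and it has an open neighborhood $V_j\Subset\Omega'$ such that either $V_j\subset\Omega$ or $V_j\cap\Omega=V_j\cap A_j$. Shrinking the $V_j$, we may assume that they are disjoint and that $\sum_j\hd(V_j\cap\p A_j\setminus S_j)\le\eps$.

Let $\zeta_j\in C_c^\infty(V_j;[0,1])$ be equal to $1$ near $S_j$, and set
$$
\bar w:=(1-\kappa)w+\frac{\kappa M}2\sum_j\zeta_j\,\chi_{A_j}\,\xi_j .
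$$
For small $\kappa>0$ we have $\bar w\in\cK$, $\int|e(\bar w)-e(w)|^2\le\eps$, and $\hd(J_{\bar w}\setminus J_w)\le\eps$. Furthermore, there is $\alpha\in(0,M)$ such that $|\bar w|\le M-\alpha$ everywhere and $\Div^j\bar w\ge\alpha\,\hd\res\p A_j$ near $S_j$. We fix
$$
\lambda:=\frac\alpha{40M},\qquad\sigma:=\lambda\eps,\qquad\delta:=(\lambda\eps)^2 .
$$

\smallskip
{\it Step 2: construction in one cube.} By the standard density theorems, at $\hd$-a.e.\ $x\in S_j$ the set $S$ has density one, and $\bar w$ and $A_j$ satisfy (a1)-(a4) in coordinates centered at $x$ in which $\ed$ is the inner normal of $A_j$. By assumption we may also suppose that $x$ is $\delta$-simple with this normal.

Fix such a point, and let $f$ describe $\p A_j$ near it. Let $r$ be so small that Propositions \ref{prop:sheet} and \ref{prop:local} apply, that $\hd(S\cap U_r)\ge r^{d-1}$, and that $|\nabla f|\le\lambda$ and $|f|\le\sigma r$ on $U'_r$. For large $n$ let $f_n$ be given by Proposition \ref{prop:sheet}. In the boundary case we replace it by $\max\{f_n,f\}$. Since $\Gamma_n\subset\cl\Omega$, this does not move the points of the graph which lie in $\Gamma_n$.

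Let $\phi:U'_r\to[0,1]$ be equal to $1$ on $U'_{(1-3\eps)r}$ and to $0$ outside $U'_{(1-2\eps)r}$, with $|\nabla\phi|\le2/(\eps r)$. Then $h_n:=\phi f_n+(1-\phi)f$ has slope at most $5\lambda$ and satisfies \eqref{new_graph}. Moreover,
$$
\hd({\rm graph}(h_n)\setminus\Gamma_n)\le C(\eps+\lambda^{-1}\sqrt\delta)\,r^{d-1}\le C\eps r^{d-1}.
$$
Proposition \ref{prop:local} now yields $\tilde w_n\in\cK$, equal to $\bar w$ outside a compact subset of $U_r$, with
\begin{equation}\label{one_cube}
\int_{U_r}|e(\tilde w_n)-e(\bar w)|^2dx+\hd(U_r\cap J_{\tilde w_n}\setminus\Gamma_n)\le C\eps\,\hd(S\cap U_r).
\end{equation}

\smallskip
{\it Step 3: covering.} We use only those cubes of Step 2 whose boundary meets $S$ in a negligible set. By the Vitali covering theorem \cite[Theorem 1.10]{Fa:1985}, finitely many disjoint such cubes cover $S$ up to measure $\eps$. For large $n$ we define $w_n$ as the corresponding $\tilde w_n$ in each cube, and as $\bar w$ elsewhere. Then $w_n\in\cK$. Since $\Gamma_0\subset\Gamma_n$, the part of $J_{w_n}\setminus\Gamma_n$ outside the cubes has measure at most $\hd(J_w\setminus\Gamma)+3\eps$. Summing \eqref{one_cube} over the cubes gives \eqref{approximate}.
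\end{proof}

\section{Existence}\label{sec:existence}

We now construct the evolution. For $s\le t$ let $\gamma(s,t):=\int_s^t\|\dot E_0\|\,d\tau$. The power $\p_t\cW(\tau,v)$ is an affine function of $e(v)$, and
\begin{equation}\label{power}
|\p_t\cW(\tau,v)-\p_t\cW(\tau,w)|\le2\|\dot E_0(\tau)\|\,\|e(v)-e(w)\| .
\end{equation}

\begin{lemma}\label{lem:close}
Let $(\Gamma,v)$ and $(\Gamma',v')$ be stable at times $s\le t$, respectively, with $\Gamma\subset\Gamma'$. Then
$$
\|e(v)-e(v')\|\le\hd(\Gamma'\setminus\Gamma)^{1/2}+2\gamma(s,t).
$$
\end{lemma}

\begin{proof}
Let $X$ be the left-hand side. The field $v'$ minimizes $\cW(t,\cdot)$ on the convex set $\{w\in\cK:\ J_w\subset\Gamma'\}$, which contains $v$. Using also \eqref{power} and the stability of $v$, we get
$$
X^2\le\cW(t,v)-\cW(t,v')\le\cW(s,v)-\cW(s,v')+2\gamma(s,t)X\le\hd(\Gamma'\setminus\Gamma)+2\gamma(s,t)X,
$$
and the assertion follows.
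\end{proof}

The errors below have the form
$$
\eta(s,t;m):=2\gamma(s,t)\big(\sqrt m+2\gamma(s,t)\big).
$$
If $\{t_j\}$ is a partition of a subinterval of $[0,T]$ and $\sum_jm_j\le\Lambda$, then by the Cauchy--Schwarz inequality
\begin{equation}\label{errors}
\sum_j\eta(t_{j-1},t_j;m_j)\le2\sqrt{\Lambda\kappa}+4\kappa,\qquad\kappa:=\gamma(0,T)\max_j\gamma(t_{j-1},t_j).
\end{equation}
By (H3) this bound tends to zero with the mesh of the partition.

\begin{proof}[Proof of Theorem \ref{teo:existence}]
Let $D_n:=\{i2^{-n}T:\ 0\le i\le2^n\}$ and $D:=\bigcup_nD_n$.

\smallskip
{\it Step 1: the discrete evolutions.} Set $(\Gamma_n(0),v_n(0)):=(\Gamma_0,v_0)$. If $s<t$ are consecutive points of $D_n$, we choose
\begin{equation}\label{scheme}
v_n(t)\in\operatorname*{argmin}_{w\in\cK}\big\{\cW(t,w)+\hd(J_w\setminus\Gamma_n(s))\big\},\qquad\Gamma_n(t):=\Gamma_n(s)\cup J_{v_n(t)} .
\end{equation}
A minimizer exists by Theorem \ref{teo:bcd} and the comments after it, and $(\Gamma_n(t),v_n(t))$ is stable at time $t$. Taking $w=0$ in \eqref{stable} we see that the strains are bounded in $L^2$.

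Write $\cF_n(t):=\cF(t,\Gamma_n(t),v_n(t))$. Testing \eqref{scheme} with $v_n(s)$ gives
$$
\cF_n(t)-\cF_n(s)\le\int_s^t\p_t\cW(\tau,v_n(s))\,d\tau .
$$
In particular $\hd(\Gamma_n(T))\le\Lambda$ for some $\Lambda$ independent of $n$.

Now let $s<t$ be arbitrary points of $D_n$. We sum the last inequality over the steps between them, and in each integral we replace the displacement by $v_n(t)$, by means of \eqref{power} and Lemma \ref{lem:close}. This gives
\begin{equation}\label{long_step}
\cF_n(t)-\cF_n(s)\le\cW(t,v_n(t))-\cW(s,v_n(t))+\eta_n(s,t),
\end{equation}
where $\eta_n(s,t):=\eta\big(s,t;\hd(\Gamma_n(t)\setminus\Gamma_n(s))\big)$. Combining \eqref{long_step} with the stability at time $s$, we obtain for every $w\in\cK$
\begin{equation}\label{almost_min}
\cW(s,v_n(t))+\hd(\Gamma_n(t)\setminus\Gamma_n(s))\le\cW(s,w)+\hd(J_w\setminus\Gamma_n(s))+\eta_n(s,t).
\end{equation}

\smallskip
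{\it Step 2: the limit.} By Theorem \ref{teo:bcd} and a diagonal argument we pass to a subsequence such that, for all $s<t$ in $D$:
\begin{itemize}
\item[--] $v_n(t)\to v(t)\in\cK$ in $L^2$, and the strains converge weakly in $L^2$;
\item[--] $\hd\res\Gamma_n(t)$ and $|e(v_n(t))|^2dx$ converge weakly* in $\Omega'$ to finite measures $\mu_t$ and $\lambda_t$;
\item[--] $\eta_n(s,t)$ converges to a number $\bar\eta(s,t)$.
\end{itemize}
We have $v(0)=v_0$ and $\mu_0=\hd\res\Gamma_0$. For every $t\in[0,T]$ we define
$$
\Gamma(t):=\Gamma_0\cup\bigcup_{s\in D,\ s\le t}J_{v(s)} .
$$
The measures $\mu_t$ increase with $t$, and $\mu_t\ge\hd\res J_{v(t)}$ by lower semicontinuity. Hence, for $t\in D$,
\begin{equation}\label{lsc_crack}
\mu_t\ge\hd\res\Gamma(t),\qquad\hd(\Gamma(t))\le\liminf_{n\to\infty}\hd(\Gamma_n(t)).
\end{equation}

\smallskip
{\it Step 3: for $t\in D$ the set $\Gamma(t)\setminus\Gamma_0$ is simply covered by $\{\Gamma_n(t)\}$.} We first prove that, for $s<t$ in $D$ and for every Borel set $B\subset\Omega'$,
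\begin{equation}\label{increment}
(\mu_t-\mu_s)(B)\le\hd(J_{v(t)}\cap B)+\bar\eta(s,t).
\end{equation}
Let $O\Subset O'\subset\Omega'$ be open, and let $\phi\in C_c^\infty(O';[0,1])$ be equal to $1$ on $O$. The field $w_n:=\phi v(t)+(1-\phi)v_n(t)$ belongs to $\cK$, and
$$
J_{w_n}\subset(J_{v(t)}\cap O')\cup(\Gamma_n(t)\setminus O).
$$
Its strain is $\phi\,e(v(t))+(1-\phi)e(v_n(t))$ up to a term which tends to zero in $L^2$. By convexity, and by the weak lower semicontinuity of the elastic energy weighted with $\phi$, we get $\cW(s,w_n)\le\cW(s,v_n(t))+o(1)$. Thus \eqref{almost_min} gives
$$
\hd\big(O\cap\Gamma_n(t)\setminus\Gamma_n(s)\big)\le\hd(J_{v(t)}\cap O')+\eta_n(s,t)+o(1).
$$
Letting $n\to\infty$ and then $O\nearrow O'$, we obtain \eqref{increment} for open sets. The general case follows by outer regularity.

For $s\in D$ let $\theta_s\ge1$ be the Radon--Nikodym derivative of $\mu_s$ with respect to $\hd\res J_{v(s)}$. Take $N$ with $t\in D_N$, let $0=t_0<\dots<t_h=t$ be the points of $D_N\cap[0,t]$, and set
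$$
B_j:=J_{v(t_j)}\setminus\Big(\Gamma_0\cup\bigcup_{i<j}J_{v(t_i)}\Big),\qquad j=1,\dots,h .
$$
These sets are disjoint, $\mu_0(B_j)=0$, and $J_{v(t_i)}\cap\bigcup_{j\ge i}B_j=B_i$. We apply \eqref{increment} only once on each time interval:
$$
\sum_j\int_{B_j}\theta_{t_j}\,d\hd\le\sum_j\mu_{t_j}(B_j)=\sum_i(\mu_{t_i}-\mu_{t_{i-1}})\Big(\bigcup_{j\ge i}B_j\Big)\le\sum_i\hd(B_i)+\eps_N .
$$
Here $\eps_N:=\sum_i\bar\eta(t_{i-1},t_i)$, which tends to zero as $N\to\infty$ by \eqref{errors}.

Given $\delta>0$, let $X$ be the set of those $x\in\Gamma(t)\setminus\Gamma_0$ for which there is no $s\in D\cap[0,t]$ with $x\in J_{v(s)}$ and $\theta_s(x)\le1+\delta$. The last estimate shows that $\hd(X\cap\bigcup_jB_j)\le\eps_N/\delta$. As $N\to\infty$ the sets $\bigcup_jB_j$ increase to $\Gamma(t)\setminus\Gamma_0$, and therefore $\hd(X)=0$.

Finally, let $s\in D\cap[0,t]$. At $\hd$-a.e.\ $x\in J_{v(s)}$ the normal $\nu$ of $J_{v(s)}$ is also the normal of $\Gamma(t)$, and
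$$
\lim_{r\to0}\frac{\mu_s(\cl{U_{r,\nu}(x)})}{(2r)^{d-1}}=\theta_s(x),\qquad\limsup_{r\to0}\frac{\lambda_s(\cl{U_{r,\nu}(x)})}{r^{d-1}}<\infty .
$$
Since $J_{v_n(s)}\subset\Gamma_n(s)\subset\Gamma_n(t)$, the sequence $\{v_n(s)\}$ shows that such a point is $\delta$-simple whenever $\theta_s(x)\le1+\delta$. This concludes the step.

\smallskip
{\it Step 4: stability.} Let $t\in D$ and $w\in\cK$. By Step 3 we can apply Theorem \ref{teo:transfer}, and we test the stability of $(\Gamma_n(t),v_n(t))$ with the resulting fields $w_n$. We get
$$
\cW(t,v(t))\le\liminf_{n\to\infty}\big(\cW(t,w_n)+\hd(J_{w_n}\setminus\Gamma_n(t))\big)\le\cW(t,w)+\hd(J_w\setminus\Gamma(t)).
$$

For $t\notin D$ we take $s_k\in D$ with $s_k\nearrow t$, and we let $v(t)\in\cK$ be the limit of a subsequence of $v(s_k)$ given by Theorem \ref{teo:bcd}. Then $J_{v(t)}\subset\Gamma(t)$ by \eqref{lsc_precrack}. Since $\Gamma(s_k)$ increases to $\Gamma(t)$, inequality \eqref{stable} passes to the limit. Hence $(\Gamma(t),v(t))$ is stable for every $t\in[0,T]$.

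\smallskip
{\it Step 5: energy balance.} By Lemma \ref{lem:close} the bounded map $t\mapsto e(v(t))$ is continuous in $L^2$ outside the countable set of discontinuities of $t\mapsto\hd(\Gamma(t))$. So $\tau\mapsto\p_t\cW(\tau,v(\tau))$ is integrable. By the same lemma, \eqref{power} and \eqref{errors}, for partitions $\{t_j\}$ of $[s,t]$ with vanishing mesh we have
\begin{equation}\label{riemann}
\sum_j\big(\cW(t_j,v(t_j))-\cW(t_{j-1},v(t_j))\big)\to\int_s^t\p_t\cW(\tau,v(\tau))\,d\tau .
\end{equation}

Write $\cF(t):=\cF(t,\Gamma(t),v(t))$. The st
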